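\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\Al}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bj}{\mathbf j}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pf}{\noindent Proof. }
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}

\begin{document}

\title[Pitman transforms, Coxeter groups and alcoves]{Pitman transforms for Coxeter groups and Brownian motion in an alcove}
\author{Claude}
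\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the Pitman transforms of an arbitrary Coxeter group as infima over composition series of modules over a preprojective algebra. This settles a conjecture of Biane, Bougerol and O'Connell. We apply the formula to extend Pitman's theorem to Brownian motion in the alcove of any affine Weyl group.
\end{abstract}
\maketitle

\section{Introduction}

By Pitman's theorem \cite{pitman}, subtracting from a real Brownian motion twice its running minimum produces a Brownian motion conditioned to stay positive. Biane, Bougerol and O'Connell \cite{bbo} attached a transformation of this kind to each simple root of a Coxeter group $W$,
$$\PP_i\pi(t)=\pi(t)-\inf_{t\geq u\geq 0}\alpha_i^\vee(\pi(u))\,\alpha_i,$$
and defined $\PP_w$ by composing them along a reduced decomposition of $w$. Their main result \cite[Theorem 3.12]{bbo} is a formula for $\PP_w$ when $W$ is a finite Weyl group, which extends Greene's formula for Young tableaux. They conjectured that a formula of the same kind holds for every Coxeter group, and left open the meaning of its index sets \cite[Remark 3.13]{bbo}. They also proved that, for finite $W$, the transform of the longest element maps Brownian motion to Brownian motion in the Weyl chamber. We shall prove the conjecture, and use it to extend the Brownian theorem to all affine Weyl groups.

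Our formula (Theorem \ref{formula}) holds for every Coxeter group of finite rank and reads
$$\PP_w\pi(t)=\pi(t)-\sum_{i}\ \inf_{\substack{(x_1,\ldots,x_n)\in S(i,w)\\ t\geq t_1\geq\ldots\geq t_n\geq0}}\Bigl(\sum_{k=1}^n p(x_k)\,\alpha^\vee_{\bar x_k}(\pi(t_k))\Bigr)\alpha_i .$$
Here the $x_k$ are vertices of a graph, each vertex $x$ having a colour $\bar x$ and a weight $p(x)>0$. One can take the graph formed by the elements of $W$ with a unique reduced decomposition. The set $S(i,w)$ lists the composition series of a module over its preprojective algebra, and this module does not depend on a decomposition of $w$. The weights generalize the Tchebycheff coefficients of the dihedral formula of \cite{bbo}. The conjecture was displayed there without weights, and we show that this literal form holds exactly when the Cartan matrix has integer entries.

The graphs we use are due to Lusztig \cite{lusztig}; see \cite{heng} for a recent use of such unfoldings. In \cite{bbo2} the Pitman transforms of the finite non-crystallographic groups are embedded in those of Weyl groups, and for these groups a weighted formula could be extracted from \cite{bbo} in this way. Our modules, and the reflections acting on them, are familiar in the simply laced case \cite{bk,gls,st}, and their flags are known to compute generalized minors \cite{gls}. We prove what we need about them directly.

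For an affine Weyl group there is no longest element, and one has to apply infinitely many transforms to a space-time Brownian motion $B$. Bougerol and Defosseux \cite{bd} treated the rank one case, by a dihedral approximation. They found that the iterates diverge, but converge to the conditioned process if the last Pitman transform is replaced by a L\'evy transform. They raised the question of higher rank. Defosseux \cite{defo} studied it in type $A$, through the random walks of Lecouvey, Lesigne and Peign\'e \cite{llp}, and proposed a conjectural correction. To our knowledge no case of higher rank has been settled.

We prove the following in every type (Theorems \ref{limit} and \ref{brownian}). Apply the transforms $\PP_{i_1},\PP_{i_2},\ldots$ to $B$ in a cyclic order, and let $B_k$ be the successive paths. There is a process $\PP_\infty B$ such that, almost surely,
$$\alpha_j^\vee(\PP_\infty B(t))=\lim_{k\to\infty,\ i_k=j}\Bigl(\alpha_j^\vee(B_{k-1}(t))-\inf_{t\geq u\geq 0}\alpha_j^\vee(B_{k-1}(u))\Bigr).$$
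This process is $B$ conditioned to stay in the affine Weyl chamber. After a time inversion it is Brownian motion in the alcove. Moreover the increments of $\PP_wB$ away from time $0$ converge to those of $\PP_\infty B$, in whatever manner $w$ goes to infinity. The proof rests on the fact that submodules can be added and intersected. This replaces the path crossing arguments of last passage percolation.

Section 2 introduces the graphs and the modules, and section 3 proves the formula. In section 4 we construct $\PP_\infty$ on H\"older paths, and in section 5 we identify the law of $\PP_\infty B$. An estimate on random Littelmann paths is left to the appendix.

\section{Pitman transforms and preprojective algebras}

\subsection{Pitman transforms}
Let $W$ be a Coxeter group with generators $s_i$, indexed by a finite set $S$. Let $l$ be the length function and $m_{ij}$ the order of $s_is_j$. A realization of $W$ consists of a real vector space $V$ and of elements $\alpha_i\in V$, $\alpha_i^\vee\in V^\vee$, whose Cartan matrix $a_{ij}=\alpha_i^\vee(\alpha_j)$ satisfies the following conditions. One has $a_{ii}=2$, $a_{ij}=0$ if $m_{ij}=2$, and $a_{ij}<0$ if $m_{ij}\geq3$. For $i\neq j$ the product $a_{ij}a_{ji}$ equals $4\cos^2(\pi/m_{ij})$ if $m_{ij}$ is finite, and is at least $4$ otherwise.

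Paths $\pi:[0,\infty)\to V$ are continuous and start at $0$. For a word $\bj=(j_1,\ldots,j_n)$ we put $\PP_\bj=\PP_{j_1}\cdots\PP_{j_n}$ and write
$$\PP_\bj\pi(t)=\pi(t)+\sum_{i\in S}K^i_\bj\pi(t)\,\alpha_i,$$
where $K_\bj^i\pi$ is the sum of the coefficients contributed by the factors $\PP_i$. When $\bj$ is a reduced word for $w$ we write $\PP_w$ and $K_w^i$.

\begin{lemma}\label{inf}
Let $f$ be a continuous real function and $I(u)=\inf_{[0,u]}f$. For $0\leq a\leq b$ one has
$$\inf_{[a,b]}(f-2I)=\inf_{[a,b]}f-I(a)-I(b).$$
\end{lemma}
\pf This is clear if $I(a)=I(b)$. Otherwise the right hand side is $-I(a)$. On $[a,b]$ one has $f-2I\geq -I\geq -I(a)$, with equality at the first time $u\geq a$ where $f(u)=I(a)$. \fin

\subsection{Unfoldings}
\begin{definition}
An unfolding of $(a_{ij})$ is a locally finite simple graph $\Gamma$, with a colour $\bar x\in S$ and a weight $p(x)>0$ for each vertex $x$, such that adjacent vertices have distinct colours and
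\begin{equation}\label{unfold}
\sum_{y\sim x,\ \bar y=j}p(y)=-a_{\bar x j}\,p(x)\qquad\text{for all }x\text{ and all }j\neq\bar x.
\end{equation}
We put $\alpha_x^\vee=p(x)\alpha^\vee_{\bar x}$.
\end{definition}

For $i\in S$, let $\Gamma_i$ be the set of words which begin with $i$, have no two equal consecutive letters, and contain no alternating factor $jkj\ldots$ of length $m_{jk}$. These represent the elements of $W$ whose reduced decomposition is unique and begins with $s_i$. Colour a word by its last letter, and join two words when one is the other with a letter appended. We obtain a tree with root $o=(i)$.

\begin{prop}\label{tree}
There are weights, with $p(o)=1$, which make $\Gamma_i$ an unfolding. They are integers if the $a_{jk}$ are integers.
\end{prop}
\pf Each component of the subgraph with two given colours $j,k$ is a chain $x_0,x_1,\ldots$ with $m_{jk}-1$ vertices, where $x_0$ is the shortest word. Say $\bar x_0=j$. Put $p_{-1}=0$, $p_0=1$ and
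$$p_{n+1}=-a_{jk}p_n-p_{n-1}\ \ (n\text{ even}),\qquad p_{n+1}=-a_{kj}p_n-p_{n-1}\ \ (n\text{ odd}).$$
If $m_{jk}\geq3$, then $p_n$ is $T_n(\frac12\sqrt{a_{jk}a_{kj}})$, multiplied by $\sqrt{a_{jk}/a_{kj}}$ for odd $n$, where $T_n(\cos\theta)=\sin((n+1)\theta)/\sin\theta$. So in all cases $p_n>0$ for $0\leq n<m_{jk}-1$, and $p_{m_{jk}-1}=0$ if $m_{jk}$ is finite. Each vertex other than $o$ is a non-initial vertex of exactly one chain. We can thus define $p$ inductively by $p(x_n)=p_n\,p(x_0)$, and (\ref{unfold}) is the above recursion. \fin

\subsection{Modules}
Fix $i\in S$, any unfolding $\Gamma$, and a vertex $o$ of colour $i$ with $p(o)=1$. Choose signs $\sg(x,y)=-\sg(y,x)$ on the edges. The preprojective algebra $\Pi$ is the complex algebra spanned by the walks in $\Gamma$, multiplied by concatenation, modulo the relations $\sum_{y\sim x}\sg(x,y)\,(x,y,x)=0$.

Let $\MM_x$ be the space of finitely supported complex functions $g$ on the walks from $x$ to $o$ such that
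\begin{equation}\label{rel}
\sum_{y\sim x_k}\sg(x_k,y)\,g(x_0,\ldots,x_k,y,x_k,\ldots,x_n)=0
\end{equation}
for every such walk $(x_0,\ldots,x_n)$ and every $0\leq k\leq n$. For $y\sim x$ define $f_{yx}:\MM_x\to\MM_y$ by $f_{yx}g(y,\ldots,o)=g(x,y,\ldots,o)$.

By a \emph{submodule} we mean a family $N$ of subspaces $N_x\subset\MM_x$, of finite total dimension $\dim N$, which is stable under the $f_{yx}$. These maps shorten walks. Hence every chain of submodules can be refined to one whose successive quotients are one dimensional, each being located at some vertex. We define $d(N)\in\R^S$ by
$$d_j(N)=\sum_{\bar x=j}p(x)\dim N_x,\qquad\text{and put}\quad\langle d,v\rangle=\sum_jd_j\,\alpha_j^\vee(v).$$

Let $\tilde N_x=\bigoplus_{y\sim x}N_y$, with an additional summand $\C$ if $x=o$, and define $\tilde\MM_x$ likewise. Consider the maps
$$\MM_x\stackrel{\rm out}{\longrightarrow}\tilde\MM_x\stackrel{\rm in}{\longrightarrow}\MM_x .$$
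The first has components $f_{yx}g$ and, if $x=o$, the value of $g$ on the trivial walk. The second is $\sum_y\sg(x,y)f_{xy}$, and vanishes on the summand $\C$. An element of $\tilde\MM_x$ is just a function on the walks from $x$ to $o$ satisfying (\ref{rel}) for $k\geq1$. It satisfies (\ref{rel}) for $k=0$ exactly when it is killed by the second map. So the first map is injective, and its image is the kernel of the second. Consequently the spaces $N_x^+={\rm out}^{-1}(\tilde N_x)$ and $N_x^-={\rm in}(\tilde N_x)$ satisfy
\begin{equation}\label{dim}
N_x^-\subset N_x\subset N_x^+,\qquad \dim N_x^++\dim N_x^-=\dim\tilde N_x .
\end{equation}

Vertices of the same colour $j$ are not adjacent. The submodules which agree with $N$ outside colour $j$ are therefore obtained by choosing freely, at each vertex $x$ of colour $j$, a subspace between $N_x^-$ and $N_x^+$. Let $\RR_jN$ be the largest one. The map $\RR_j$ preserves inclusions. For a word $\bj=(j_1,\ldots,j_n)$ we put
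$$M_\bj=\RR_{j_n}\cdots\RR_{j_1}0 .$$

Let $(e_j)$ be the canonical basis of $\R^S$. The group $W$ acts on $\R\omega\oplus\R^S$ by $s_j\omega=\omega-\delta_{ij}e_j$ and $s_je_k=e_k-a_{kj}e_j$. If $l(ws_j)>l(w)$ then $we_j$ has nonnegative coordinates \cite[Proposition 4.2.5]{bb}. Put $\wt(N)=\omega-d(N)$. The next result is known in the simply laced case, see \cite{st}.

\begin{prop}\label{extremal}
For each $w\in W$ there is a unique submodule $M_w$ with $\wt(M_w)=w^{-1}\omega$. It equals $M_\bj$ for every reduced word $\bj$ of $w$.
\end{prop}
\pf Given $N$ and $j$, by (\ref{dim}) there is a submodule $N'$ which agrees with $N$ outside colour $j$ and has $\dim N'_x=\dim\tilde N_x-\dim N_x$ for $\bar x=j$. By (\ref{unfold}),
$$d_j(N')=\delta_{ij}-d_j(N)-\sum_{k\neq j}a_{kj}d_k(N),$$
that is, $\wt(N')=s_j\wt(N)$. The set of weights of submodules is thus stable under $W$. It is contained in $\omega-\R_+^S$.

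The proposition is clear for $w=1$. Suppose that it holds for $w$, and that $l(ws_j)>l(w)$. Let $N$ have weight $s_jw^{-1}\omega$. Then $N'=M_w$, so $N\subset\RR_jM_w$, and $\wt(\RR_jM_w)=s_jw^{-1}\omega-\lambda e_j$ with $\lambda\geq0$. Applying $ws_j$, we see that $\omega+\lambda we_j$ is the weight of a submodule. Hence $\lambda=0$ and $N=\RR_jM_w$. \fin

\section{A formula for $\PP_w$}

\subsection{Flags}
A \emph{flag} of a submodule $M$ on $[a,t]$ is a nonincreasing right continuous family $N(u)$, $a\leq u\leq t$, of submodules of $M$, with $N(t)=0$. We agree that $N(a-)=M$. The \emph{exit times} at $x$ form the multiset in which $u$ occurs $\dim N_x(u-)/N_x(u)$ times. The \emph{value} of the flag for a path $\pi$ is
\begin{equation}\label{value}
-\int_a^t\langle d(N(u)),d\pi(u)\rangle=-\sum_x\ \sum_{\tau\text{ exit time at }x}\alpha_x^\vee(\pi(\tau)-\pi(a)).
\end{equation}
Let $G_M(\pi;a,t)$ be the supremum of the values. Let $S(M)$ be the finite set of sequences $(x_1,\ldots,x_n)$ for which there is a composition series $0=M^0\subset\ldots\subset M^n=M$ with $M^k/M^{k-1}$ located at $x_k$. Refining flags to composition series gives
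\begin{equation}\label{G}
G_M(\pi;a,t)=-\inf_{\substack{(x_1,\ldots,x_n)\in S(M)\\ t\geq t_1\geq\ldots\geq t_n\geq a}}\ \sum_{k=1}^n\alpha_{x_k}^\vee(\pi(t_k)-\pi(a)).
\end{equation}
So the supremum is attained, is nondecreasing in $t$, and is continuous in $(\pi,a,t)$. We also record the following fact.

\medskip
\noindent $(*)$ \emph{If $M\subset M'$ and $N$ is a flag of $M'$, the value of $N$ is that of the flag $N\cap M$ of $M$, plus one term $-\alpha_x^\vee(\pi(\tau)-\pi(a))$ for each composition factor of $M'/M$, where $x$ is the location of the factor.}

\subsection{The action of one Pitman transform}
\begin{prop}\label{step}
Let $M$ be a submodule, $j\in S$, and $I(u)=\inf_{[0,u]}\alpha_j^\vee(\pi)$. Then
$$G_{\RR_jM}(\pi;0,t)=G_M(\PP_j\pi;0,t)-\delta_{ij}I(t).$$
\end{prop}
\pf Put $f=\alpha_j^\vee(\pi)$. Take a flag $N$ of $\RR_jM$ on $[0,t]$. We first optimize its components of colour $j$, keeping the others fixed.

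Let $\bar x=j$ and $L=(\RR_jM)_x$. For $u<t$ put $F^\pm(u)=N(u)_x^\pm\subset L$, and set $F^\pm(t)=0$, $F^\pm(0-)=L$. The component at $x$ may be any filtration $F$ with $F^-\subset F\subset F^+$. Two filtrations have a common adapted basis. So there are a basis $(e)$ of $L$ and times $\tau^-(e)\leq\tau^+(e)$ such that $F^\pm(u)$ is spanned by the $e$ with $u<\tau^\pm(e)$. Put $J_e=[\tau^-(e),\tau^+(e)]$. We claim that the best contribution of $x$ to (\ref{value}) is
\begin{equation}\label{best}
-p(x)\sum_e\inf_{J_e}f .
\end{equation}
This value is reached by letting each $e$ exit at a minimum point of $f$ on $J_e$. Conversely let $F$ be given. The number of $e$ with $J_e\subset[a,b]$ is the dimension of the image of $F^-(a-)$ in $L/F^+(b)$. This is at most $\dim F(a-)/F(b)$, the number of exit times of $F$ in $[a,b]$. Any union of intervals $J_e$ is a disjoint union of closed intervals. Hence Hall's marriage theorem gives a bijection which assigns to each $e$ an exit time of $F$ lying in $J_e$. The claim follows.

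Now replace $\pi$ by $\PP_j\pi$, so that $f$ becomes $f-2I$. By Lemma \ref{inf}, the quantity (\ref{best}) increases by $p(x)\sum_e(I(\tau^-(e))+I(\tau^+(e)))$. By (\ref{dim}), the nonzero times $\tau^\pm(e)$ are the nonzero exit times at the neighbours of $x$, together with $t$ if $x=o$. Since $I(0)=0$, the total increase over the vertices of colour $j$ is
$$\delta_{ij}I(t)+\sum_{\bar y\neq j}\ \Bigl(\sum_{x\sim y,\ \bar x=j}p(x)\Bigr)\sum_{\tau\text{ exit time at }y}I(\tau).$$
On the other hand, the contribution of an exit time $\tau$ at a vertex $y$ with $\bar y\neq j$ increases by $p(y)a_{\bar yj}I(\tau)$. By (\ref{unfold}) these terms cancel the above sum. Maximizing over the components which were kept fixed, we get
$$G_{\RR_jM}(\PP_j\pi;0,t)=G_{\RR_jM}(\pi;0,t)+\delta_{ij}I(t).$$
Finally $\alpha_j^\vee(\PP_j\pi)\geq0$, and all composition factors of $\RR_jM/M$ have colour $j$. By $(*)$, the left hand side equals $G_M(\PP_j\pi;0,t)$. \fin

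\subsection{The formula}
For each $i\in S$ choose an unfolding and a vertex $o$ as above, for instance $\Gamma_i$ and its root. Write $M^i_\bj$ and $M^i_w$ for the corresponding submodules, and put $S(i,w)=S(M_w^i)$.

\begin{theorem}\label{formula}
For every realization of a Coxeter group, every word $\bj$ and every path $\pi$, one has $K^i_\bj\pi(t)=G_{M^i_\bj}(\pi;0,t)$. In particular, for all $w\in W$,
\begin{equation}\label{main}
\PP_w\pi(t)=\pi(t)-\sum_{i\in S}\ \inf_{\substack{(x_1,\ldots,x_n)\in S(i,w)\\ t\geq t_1\geq\ldots\geq t_n\geq0}}\Bigl(\sum_{k=1}^np(x_k)\,\alpha^\vee_{\bar x_k}(\pi(t_k))\Bigr)\alpha_i .
\end{equation}
\end{theorem}
\pf Both sides of the first identity vanish for the empty word. If $\bj=(\bj',j)$, then $K^i_\bj\pi=K^i_{\bj'}\PP_j\pi-\delta_{ij}I$ and $M^i_\bj=\RR_jM^i_{\bj'}$. The identity follows by induction from Proposition \ref{step}. Then (\ref{main}) follows from (\ref{G}) and Proposition \ref{extremal}. \fin

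The braid relations for the $\PP_i$ were not used, so we have also obtained a new proof of them.

\begin{cor}
Assume that the simple roots are linearly independent, and likewise the simple coroots. A formula of the form (\ref{main}) with all weights equal to $1$ exists for every $w$ if and only if all the $a_{ij}$ are integers.
\end{cor}
\pf If the $a_{ij}$ are integers, so are the weights of $\Gamma_i$. Replace each $x_k$ by $p(x_k)$ consecutive copies of $\bar x_k$. The infimum is unchanged, since consecutive equal letters are optimally placed at the same time. Conversely let $i\neq j$ and $\pi(t)=tv$, where $\alpha_k^\vee(v)=-\delta_{jk}$. The coefficient of $\alpha_i$ in $\PP_i\PP_j\pi(1)-v$ is $-a_{ij}$, while a formula without weights gives an integer. \fin

\section{Infinite products of Pitman transforms}

\subsection{Affine Weyl groups}\label{affine}
Let $R$ be an irreducible reduced root system in a euclidean space $E$ of dimension $r$, with long roots of square length $2$. We use the associated untwisted affine Lie algebra \cite[Chapter 6]{kac}. Its weights lie in $\hat V=\R\Lambda_0\oplus E\oplus\R\delta$. The invariant form extends that of $E$, with $\Lambda_0,\delta$ isotropic and orthogonal to $E$, and $(\Lambda_0,\delta)=1$. Now $W$ is the affine Weyl group and $S=\{0,\ldots,r\}$.

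We work in $V=\hat V/\R\delta=\R\times E$. The $\alpha_j^\vee$ form a basis of $V^\vee$. The chamber where they are all positive is $\CC=\{(t,tx):t>0,\ x\in\Al\}$, where
$$\Al=\{x\in E: 0<(\alpha,x)<1\text{ for all }\alpha\in R^+\}$$
is the alcove. The group $W$ preserves the first coordinate $t$, and acts on $\{1\}\times E$ as the reflection group of $\Al$. Every irreducible affine reflection group arises in this way, up to a similarity. The translation by an element $\theta$ of the coroot lattice acts on $\hat V$ by
\begin{equation}\label{transl}
v\mapsto v+t\theta-\bigl((v,\theta)+\tfrac t2|\theta|^2\bigr)\delta,\qquad t=(v,\delta).
\end{equation}

A \emph{space-time path} is a path $\pi(t)=(t,b(t))$ where $b$ is locally H\"older of some exponent $\kappa\in(0,1]$. Let $(i_k)_{k\geq1}$ be a sequence of period $q=r+1$ which takes every value in $S$, and let $c=s_{i_q}\cdots s_{i_1}$. All the words $s_{i_k}\cdots s_{i_1}$ are reduced \cite{speyer}. Put $\pi_0=\pi$, $\pi_k=\PP_{i_k}\pi_{k-1}$ and
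\begin{equation}\label{y}
y_k(t)=\alpha_{i_k}^\vee(\pi_{k-1}(t))-\inf_{[0,t]}\alpha_{i_k}^\vee(\pi_{k-1})=\tfrac12\alpha_{i_k}^\vee(\pi_{k-1}(t)+\pi_k(t)).
\end{equation}

\begin{theorem}\label{limit}
For every space-time path $\pi$ there is a unique path $\PP_\infty\pi$ such that, for $0<s\leq t$,
$$\lim_{l(w)\to\infty}\bigl(\PP_w\pi(t)-\PP_w\pi(s)\bigr)=\PP_\infty\pi(t)-\PP_\infty\pi(s).$$
It takes its values in $\overline\CC$, its first coordinate is $t$, and for each $j\in S$
$$\alpha_j^\vee(\PP_\infty\pi)=\lim_{k\to\infty,\ i_k=j}y_k\qquad\text{uniformly on compact sets.}$$
\end{theorem}

For the proof we use an unfolding with $p\equiv1$ in which $\Gamma$ is a simply laced extended Dynkin graph. In types $\tilde A_r$ ($r\geq2$), $\tilde D_r$, $\tilde E_r$ we take the diagram itself, and in type $\tilde A_1$ a square. In types $\tilde B_r,\tilde C_r,\tilde F_4,\tilde G_2$ we take $\tilde D_{2r},\tilde D_{r+2},\tilde E_7,\tilde E_6$, coloured by the orbits of the usual folding automorphism. We omit the index $i$ when it is fixed.

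\begin{lemma}\label{exhaust}
For each $n$, every submodule of dimension at most $n$ is contained in $M_w$ as soon as $l(w)$ is large enough.
\end{lemma}
\pf A submodule $N$ is contained in $M_\bj$, where $\bj$ lists the colours of one of its composition series. If $\bj$ is a subword of $\bj'$ then $M_\bj\subset M_{\bj'}$. Proper parabolic subgroups of $W$ are finite, so every long enough factor of a reduced word contains all the letters. A long enough reduced word thus contains every word of length $n$ as a subword. \fin

\subsection{Convergence of the increments}
For $a\leq s\leq t$ put
$$D_M(a;s,t)=G_M(\pi;a,t)-G_M(\pi;a,s)\geq0,$$
and write $D_w=D_{M_w}$.

\begin{lemma}\label{cross}
Let $a\leq a'\leq s\leq t$ and let $M,M'$ be submodules. If some optimal flag $N$ of $M$ on $[a,t]$ satisfies $N(a')\subset M'$, then $D_M(a;s,t)\leq D_{M'}(a';s,t)$. In particular $D_M(a;s,t)$ is nondecreasing in $M$ and in $a$.
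\end{lemma}
\pf Let $N'$ be an optimal flag of $M'$ on $[a',s]$, extended by $0$ after $s$. Then $N+N'$ is a flag of $M'$ on $[a',t]$. The family equal to $N$ before $a'$, and to $N\cap N'$ from $a'$ on, is a flag of $M$ on $[a,s]$. Since $d(N+N')+d(N\cap N')=d(N)+d(N')$, we get
$$G_M(\pi;a,t)+G_{M'}(\pi;a',s)\leq G_M(\pi;a,s)+G_{M'}(\pi;a',t).$$ \fin

The next lemma says that optimal flags come down from infinity in an arbitrarily short time.

\begin{lemma}\label{depth}
Let $0<\epsilon\leq t\leq T$, and suppose that $b$ has $\kappa$-H\"older constant at most $H$ on $[0,T]$. Every optimal flag $N$ on $[0,t]$, of any submodule, satisfies $\dim N(\epsilon)\leq n_0$, where $n_0$ depends only on $\epsilon,T,H,\kappa$ and $W$.
\end{lemma}
\pf Fix $\mu_0\in\Al$. We first show that there is a constant $C_0$ such that, for every submodule $M$ and every $x\in E$,
\begin{equation}\label{quad}
-\langle d(M),(1,x)\rangle\leq C_0|x-\mu_0|^2 .
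\end{equation}
Choose $\bj$ with $M\subset M_\bj$. The left hand side is the value of a flag of $M_\bj$ on $[0,1]$ for the linear path $u\mapsto u(1,x)$. By Theorem \ref{formula} it is at most the coefficient $K^i_\bj$ of this path at time $1$. Now $\PP_j$ either fixes a linear path, or reflects $x$ in a wall separating $x$ from $\mu_0$. In the latter case it contributes a coefficient proportional to the distance from $x$ to the wall. It also decreases $|x-\mu_0|^2$ by four times the product of the distances of $x$ and $\mu_0$ to the wall. Summing over the word gives (\ref{quad}).

Put $n(u)=\langle d(N(u)),(1,\mu_0)\rangle$. This is nonincreasing, and comparable to $\dim N(u)$. Applying (\ref{quad}) at the point $2x-\mu_0$ gives
$$-\langle d(N(u)),(1,x)\rangle\leq-\tfrac12n(u)+2C_0|x-\mu_0|^2 .$$
For $0<\sigma\leq1$ let $b_\sigma(u)=\sigma^{-1}\int_u^{u+\sigma}b(v\wedge T)\,dv$. Then $|b-b_\sigma|\leq H\sigma^\kappa$ and $|\dot b_\sigma|\leq H/\sigma$ on $[0,T]$. Replacing $N$ by $0$ from time $u$ on cannot increase its value, so
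$$0\leq-\int_u^t\langle d(N(v)),d\pi(v)\rangle .$$
Split $\pi(v)$ as $(v,b_\sigma(v))+(0,b(v)-b_\sigma(v))$. Use the above inequality for the first part, and the right hand side of (\ref{value}) for the second. With $\Phi(u)=\int_u^tn(v)\,dv$ we obtain
$$\Phi(u)\leq C_1\bigl(\sigma^{-2}+\sigma^\kappa n(u)\bigr)\qquad(0<\sigma\leq1),$$
where $C_1$ depends only on $H$, $T$ and $W$. If $\Phi(u)\geq2C_1$, take $\sigma^2=2C_1/\Phi(u)$. This gives $-\Phi'(u)=n(u)\geq C_2\Phi(u)^{1+\kappa/2}$ with $C_2>0$. As $\Phi$ is nonincreasing, integration yields
$$\Phi(u)\leq\max\bigl(2C_1,(C_2\kappa u/2)^{-2/\kappa}\bigr).$$
We conclude since $n(\epsilon)\leq2\Phi(\epsilon/2)/\epsilon$. \fin

By Lemmas \ref{exhaust} and \ref{cross}, $D_w(a;s,t)$ converges to $D(a;s,t)=\sup_wD_w(a;s,t)$ as $l(w)\to\infty$. Combining them with Lemma \ref{depth}, we find $v\in W$, depending only on $\epsilon,T,H,\kappa$, such that
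\begin{equation}\label{sandwich}
D_w(0;s,t)\leq D(0;s,t)\leq D_v(\epsilon;s,t)\qquad(w\in W,\ \epsilon\leq s\leq t\leq T).
\end{equation}
These three quantities are nonnegative additive functions of the interval $[s,t]$. Hence $D(0;s,t)$ is finite and continuous for $0<s\leq t$. By monotonicity in $s$ and $t$, the convergence is locally uniform there. Restoring the index $i$, Theorem \ref{formula} gives
\begin{equation}\label{incr}
\lim_{l(w)\to\infty}\bigl(\PP_w\pi(t)-\PP_w\pi(s)\bigr)=\pi(t)-\pi(s)+\sum_iD^i(0;s,t)\,\alpha_i .
\end{equation}

\subsection{An estimate near the origin}
\begin{prop}\label{origin}
There is a constant $C$ such that $0\leq y_k(t)\leq C\sup_{[0,t]}|\pi|$ for all $k$, all $t$ and all space-time paths $\pi$.
\end{prop}
\pf Write $M_n=M_{c^n}=(\RR_{i_1}\cdots\RR_{i_q})^n0$ and $K_n=K_{c^n}\pi(t)$. We shall bound a second difference of $K_n$ from above, then from below.

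Order the colours as the $\RR_j$ are applied, that is $i_q$ first and $i_1$ last. Give a step $x\to y$ degree $1$ if $\bar y$ comes after $\bar x$, and degree $0$ otherwise. This defines a grading of $\Pi$, with finitely many walks of each degree. For $n\geq1$, an element $g\in\MM_x$ vanishes on the walks of degree $\geq n$ if and only if each $f_{yx}g$ vanishes on those of degree $\geq n-\deg(x\to y)$. By induction on the successive operators $\RR_j$, it follows that $M_n$ consists of the functions vanishing on the walks of degree $\geq n$.

Since $\Gamma$ is an extended Dynkin graph, $\Pi$ is isomorphic to $e(\C[u,v]\rtimes G)e$, where $G$ is a finite subgroup of $SL_2(\C)$ and $e$ is a full idempotent \cite[\S3]{cbh}. Its centre is therefore the infinite dimensional algebra $\C[u,v]^G$, and multiplication by a nonzero central element is injective. The centre of a graded algebra is graded. So there is a nonzero central element $z$, homogeneous of some degree $\nu>0$. Replacing $z$ by a power, we may assume that $c^\nu$ is a translation, by $\theta$ say. The formula $(zg)(\gamma)=g(\gamma z)$ defines a map on each $\MM_x$, and these maps commute with the $f_{yx}$. Being the transpose of an injective map of degree $\nu$, it satisfies $zM_{n+\nu}=M_n$ for all $n\geq0$.

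Let $n\geq\nu$. For submodules $N\subset M_{n+\nu}$ and $N'\subset M_{n-\nu}$, the map $(g,g')\mapsto zg-g'$ gives an exact sequence
\begin{equation}\label{exact}
0\to N\cap z^{-1}N'\to N\oplus N'\to zN+N'\to0 .
\end{equation}
Its last term is contained in $M_n$, and its first in $M'=M_{n+\nu}\cap z^{-1}M_{n-\nu}$. Applying this to two optimal flags, we get
$$K_{n+\nu}+K_{n-\nu}\leq K_n+G_{M'}(\pi;0,t).$$
Now $M'\supset M_n$. By (\ref{exact}) for the full modules, and Proposition \ref{extremal},
$$d(M')-d(M_n)=d(M_{n+\nu})+d(M_{n-\nu})-2d(M_n)=c^{\nu-n}(c^{-\nu}-1)\,d(M_\nu).$$
Identify $\R^S$ with $V^\vee$ by $e_j\mapsto\alpha_j^\vee$. Since $c^\nu$ is a translation, $(c^{-\nu}-1)d(M_\nu)$ is a multiple of the first coordinate, which is $W$-invariant. So $\dim M'/M_n$ does not depend on $n$, and $(*)$ gives
\begin{equation}\label{upper}
K^i_{n+\nu}+K^i_{n-\nu}-2K^i_n\leq C'\sup_{[0,t]}|\pi|\qquad(i\in S).
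\end{equation}

For the lower bound, lift $\pi$ to $\hat V$ and apply the Pitman transforms there. This changes neither the $K_n^i$ nor the $y_k$. By (\ref{y}),
$$\pi_k=s_{i_k}\pi_{k-1}+y_k\alpha_{i_k},\qquad \pi_{k-1}=s_{i_k}\pi_k+y_k\alpha_{i_k}.$$
Starting from $k=nq$, iterate the first relation forwards and the second backwards, $\nu q$ times each. Since the words are reduced, there are positive roots $\beta_k$ such that
$$\pi_{(n+\nu)q}+\pi_{(n-\nu)q}=(c^\nu+c^{-\nu})\pi_{nq}+\sum_{(n-\nu)q<k\leq(n+\nu)q}y_k\beta_k .$$
By (\ref{transl}) this reads, at time $t$,
$$\sum_i(K^i_{n+\nu}+K^i_{n-\nu}-2K^i_n)\,\alpha_i+t|\theta|^2\delta=\sum_{(n-\nu)q<k\leq(n+\nu)q}y_k(t)\,\beta_k .$$
The simple roots are linearly independent in $\hat V$. Take the sum of the coordinates of both sides. Since $y_k\geq0$ and $t\leq|\pi(t)|$, the result follows from (\ref{upper}). \fin

\subsection{End of proof of Theorem \ref{limit}}
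By (\ref{y}) and (\ref{incr}), as $k\to\infty$ with $i_k=j$, the difference $y_k(t)-y_k(s)$ converges to the value of $\alpha_j^\vee$ on the right hand side of (\ref{incr}). The convergence is locally uniform in $0<s\leq t$. By Proposition \ref{origin} the $y_k$ are uniformly small near $0$. Hence they converge along $i_k=j$, uniformly on compact sets, to a nonnegative continuous function vanishing at $0$. Define $\alpha_j^\vee(\PP_\infty\pi)$ to be this limit. The path $\PP_\infty\pi$ lies in $\overline\CC$ and has the increments (\ref{incr}). These increments determine it, and show that its first coordinate is $t$. \fin

\section{Representation of Brownian motion in an alcove}

\subsection{Brownian motion in an alcove}\label{alcove}
Let $k_t(x,y)$ be the heat kernel of $E$. The kernel of Brownian motion killed at the boundary of $\Al$ is $k_t^0(x,y)=\sum_{w\in W}\det(w)k_t(x,wy)$. Its ground state is $\phi(x)=\prod_{\alpha\in R^+}\sin\pi(\alpha,x)$, with eigenvalue $-\lambda_1$, say. By Poisson summation (see \cite{frenkel}), $k^0_t(x,y)/(\phi(x)\phi(y))$ is a constant multiple of
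$$\sum_\lambda e^{-2\pi^2|\lambda+\rho_R|^2t}\chi_\lambda(x)\overline{\chi_\lambda(y)} .$$
Here $\rho_R$ is half the sum of $R^+$, and the $\chi_\lambda$ are the irreducible characters of the simply connected compact group. They are bounded by their dimensions, so
\begin{equation}\label{ground}
\frac{e^{\lambda_1t}k_t^0(x,y)}{\phi(x)\phi(y)}\ \text{ tends to a positive constant as }t\to\infty,\text{ uniformly in }x,y.
\end{equation}
\emph{Brownian motion in the alcove} is the Markov process with transition densities $e^{\lambda_1t}k_t^0(x,y)\phi(y)/\phi(x)$. These extend continuously to $x\in\overline\Al$.

Let $B(t)=(t,b(t))$, where $b$ is a standard Brownian motion in $E$ with drift $\mu$, starting at $0$.

\begin{theorem}\label{brownian}
Let $\mu\in\overline\Al$ and write $\PP_\infty B(t)=(t,A(t))$. Then $(tA(1/t))_{t>0}$ is a Brownian motion in the alcove, started from $\mu$.
\end{theorem}

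Until the last lines of the proof we assume that $\mu\in\Al$. Put $\xi=\Lambda_0+\mu$ and, for $v\in V$ with positive first coordinate,
$$h(v)=\sum_{w\in W}\det(w)\,e^{(\xi,wv-v)} .$$
This is continuous, and does not depend on the lift of $v$ to $\hat V$. Taking an isotropic lift, one finds
$$h(s,sx)=k^0_{1/s}(\mu,x)/k_{1/s}(\mu,x).$$
Start $B$ at time $s$ from $(s,sx)$, with $x\in\Al$. Then $ub(1/u)$, $0<u\leq1/s$, is a Brownian bridge from $\mu$ to $x$, as one checks on the mean and covariance. So $h(s,sx)>0$ is the probability that $B$ stays in $\CC$ forever. Under time inversion, conditioning on this event becomes conditioning the bridge to stay in $\Al$.

\subsection{A continuity property}
\begin{prop}\label{cont}
For any drift, almost every path $\pi$ of $B$ has the following property. Let $\pi^m$ be space-time paths converging locally uniformly to $\pi$. Suppose that, for some $\kappa>0$, their $\kappa$-H\"older constants are bounded on each compact interval. Then $\PP_\infty\pi^m\to\PP_\infty\pi$ locally uniformly.
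\end{prop}
\pf Fix rationals $0<s<t$. As $\epsilon\downarrow0$, the variable $D(\epsilon;s,t)$ decreases to a limit which is at least $D(0;s,t)$, by Lemma \ref{cross}. The increments of $B$ are stationary, so $D(\epsilon;s,t)$ has the law of $D(0;s-\epsilon,t-\epsilon)$. The latter tends to $D(0;s,t)$. The limit thus has the same law as $D(0;s,t)$, and therefore equals it almost surely.

Let $\pi$ be a path for which this holds for all $i$ and all rational $s<t$. Apply (\ref{sandwich}) to $\pi^m$, with $v$ independent of $m$. Since $D_w$ and $D_v$ are continuous functions of the path, all limit points of the sequence $D(0;s,t)$ computed for $\pi^m$ lie between the numbers $D_w(0;s,t)$ and $D(\epsilon;s,t)$ computed for $\pi$. Let $l(w)\to\infty$ and $\epsilon\to0$. We obtain convergence for rational $s,t$, hence locally uniformly in $0<s\leq t$ by monotonicity. By (\ref{incr}) the increments of $\PP_\infty\pi^m$ converge. Finally $\PP_\infty\pi^m(s)\in\{s\}\times s\overline\Al$ is uniformly small for small $s$. \fin

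\subsection{Random Littelmann paths}
We use the following results of Littelmann \cite{littel}. Let $\mathcal B$ be the set of paths in $\hat V$ generated by the root operators $e_j,f_j$ from the path $u\mapsto u\Lambda_0$, $0\leq u\leq1$. Then $\sum_{\eta\in\mathcal B}e^{\eta(1)}$ is the character ${\rm ch}_{\Lambda_0}$ of the irreducible module of highest weight $\Lambda_0$. The set of concatenations of $n$ paths of $\mathcal B$, parametrized by $[0,n]$, is stable under the root operators. Each of its connected components contains exactly one dominant path $\gamma$, and has character ${\rm ch}_{\gamma(n)}$.

On these paths $\PP_j$ is the highest power of $e_j$ that can be applied \cite[\S2.2]{bbo}. It raises the endpoint unless it fixes the path. So the sequence $\pi_k$ of section \ref{affine} is eventually equal to $\gamma$, and $\PP_\infty\pi=\gamma$ modulo $\delta$.

For an integer $m\geq1$, give $\eta\in\mathcal B$ a probability proportional to $e^{(\xi,\eta(1))/m}$. Let $Z$ be the concatenation of independent paths with this law, as in \cite{llp,defo}. Let $Z^+$ be the associated dominant path. Summing over a component and using the Weyl--Kac formula, we get, for a dominant concatenation $\gamma$,
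\begin{equation}\label{doob}
\mathbb P(Z^+=\gamma\text{ on }[0,n])=\mathbb P(Z=\gamma\text{ on }[0,n])\ \frac{h((\gamma(n)+\rho)/m)}{h(\rho/m)},
\end{equation}
where $\rho$ is the affine Weyl vector. This is the discrete Pitman theorem of \cite{llp}. Define a space-time path by $B^m(t)=Z(mt)/m$ modulo $\delta$, so that $\PP_\infty B^m(t)=Z^+(mt)/m$ modulo $\delta$.

\begin{lemma}\label{walk}
The paths $B^m$ converge in law to $B$, locally uniformly. On each compact interval their $1/10$-H\"older constants form a tight family.
\end{lemma}
The proof is given in the appendix.

\subsection{Proof of Theorem \ref{brownian}}
Put $Y=\PP_\infty B$. Apply Skorokhod's representation theorem, along subsequences, to the paths $B^m$ together with their H\"older constants. Lemma \ref{walk} and Proposition \ref{cont} show that $Y^m=\PP_\infty B^m$ converges in law to $Y$.

Let $0<s<t$ be multiples of $1/m$, and let $X^m(u)=Y^m(s)+\tilde B^m(u-s)$ for $u\in[s,t]$, where $\tilde B^m$ is an independent copy of $B^m$. By (\ref{doob}), for a bounded functional $\Psi$ of paths on $[s,t]$,
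$$\E\bigl[h(Y^m(s)+\tfrac\rho m)\Psi(Y^m)\bigr]=\E\bigl[\Psi(X^m)\,1_{\{X^m\subset\overline\CC\}}\,h(X^m(t)+\tfrac\rho m)\bigr].$$
Now take arbitrary $0<s<t$, approximate them by multiples of $1/m$, and let $\Psi$ be continuous. On $[s,t]$, a space-time Brownian motion started in $\overline\CC$ almost surely either stays in $\CC$ or leaves $\overline\CC$. Also $h$ is continuous, and bounded on the relevant part of $\overline\CC$. So we can pass to the limit and obtain
\begin{equation}\label{markov}
\E[h(Y(s))\Psi(Y)]=\E\bigl[\Psi(X)\,1_{\{X\subset\CC\}}\,h(X(t))\bigr],
\end{equation}
where $X(u)=Y(s)+\tilde B(u-s)$ and $\tilde B$ is an independent copy of $B$.

By (\ref{incr}), on each interval $[s,\infty)$ with $s>0$, the process $Y-B$ is adapted, continuous and of locally finite variation. Hence $\alpha_j^\vee(Y)$ is a semimartingale whose quadratic variation is a positive multiple of the time. By the occupation time formula it spends no time at $0$. Thus, for almost every $s$, we have $Y(s)\in\CC$ almost surely.

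For such an $s$ we may divide by $h(Y(s))$ in (\ref{markov}). Given $Y(s)=(s,sx)$, the process $Y$ after time $s$ is then $B$ started from this point and conditioned to stay in $\CC$ forever. By section \ref{alcove}, the process $A^*(u)=uA(1/u)$, $u\leq1/s$, is conditionally a Brownian bridge from $\mu$ to $x$, conditioned to stay in $\Al$. On $[0,u]$ with $u<1/s$, its density with respect to Brownian motion started from $\mu$ is
$$1_{\{A^*[0,u]\subset\Al\}}\ \frac{k^0_{1/s-u}(A^*(u),x)}{k^0_{1/s}(\mu,x)} .$$
Let $s\to0$. By (\ref{ground}) the ratio converges uniformly to $e^{\lambda_1u}\phi(A^*(u))/\phi(\mu)$. This proves the theorem for $\mu\in\Al$.

If $\mu$ lies on the boundary, take $\mu_m\in\Al$ tending to $\mu$ and apply Proposition \ref{cont} to the paths $B(t)+(0,t(\mu_m-\mu))$. The result follows from the continuity of the transition densities in the starting point. \fin

\begin{remark}
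For $r=1$, Theorems \ref{limit} and \ref{brownian} give back the representation theorem of \cite{bd}. In that case it is also shown in \cite{bd} that $\PP_wB(t)-\PP_\infty B(t)$ is asymptotically deterministic. Theorem \ref{limit} shows, in any rank, that this difference is asymptotically independent of $t>0$. We have not proved that it is asymptotically deterministic when $r\geq2$.
\end{remark}

\section{Appendix. Proof of Lemma \ref{walk}}
Let $\eta$ be one step of $Z$ and $\bar\eta$ its component in $E$. Constants may depend on $\mu$ and on the interval $[0,T]$, but not on $m$.

The weights of the module have the form $\Lambda_0+\beta-n\delta$, with $\beta$ in the root lattice of $R$. Their multiplicities are invariant under the translations (\ref{transl}), which preserve $n-|\beta|^2/2$. Therefore $\mathbb P(\bar\eta(1)=\beta)$ equals $e^{-|\beta-\mu|^2/2m}$ times a factor depending only on $m$ and on the class of $\beta$ modulo the coroot lattice. Apply Poisson summation in each class. We find that $\bar\eta(1)$ has mean $\mu+o(1)$ and covariance $m({\rm Id}+o(1))$, and that each moment of $\bar\eta(1)/\sqrt m$ is bounded. Let $\hat B^m$ be the linear interpolation of $B^m$ between the multiples of $1/m$. By the invariance principle, $\hat B^m$ converges in law to $B$. By Kolmogorov's criterion its $1/3$-H\"older constants on $[0,T]$ are tight. It remains to control $B^m-\hat B^m$.

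Put $\varepsilon_j=-\inf_{[0,1]}\alpha_j^\vee(\eta)$, and let $k\geq1$ be an integer. On the set where $\varepsilon_j\geq k$ and $\alpha_j^\vee(\eta(1))>-k$, the map $e_j^k$ is defined and injective. It increases the probability, and its values satisfy $\alpha_j^\vee(\eta(1))>k$. Hence
$$\mathbb P(\varepsilon_j\geq k)\leq\mathbb P(|\alpha_j^\vee(\eta(1))|\geq k).$$
Since the alcove is bounded, $\sup|\bar\eta|\leq C(1+\max_j\varepsilon_j)$. So each moment of $\sup|\bar\eta|/\sqrt m$ is bounded. With probability tending to $1$, all the steps up to time $mT+1$ therefore satisfy $\sup|\bar\eta|\leq m^{2/3}$, and then $|B^m-\hat B^m|\leq2m^{-1/3}$ on $[0,T]$.

Next let $n$ be the height of $\Lambda_0-\eta(1)$. The path $\eta$ is obtained from the straight path by $n$ operators $f_j$, each of which reflects the derivative on some subintervals. Its derivative thus takes values $w\Lambda_0$ with $l(w)\leq n$, and $\bar\eta$ has Lipschitz constant at most $Cn$. The probability of $\eta$ is at most $e^{-(\xi,\Lambda_0-\eta(1))/m}$, and $(\xi,\Lambda_0-\eta(1))\geq 2C_3n$ for some $C_3>0$. Comparing with the character of the Verma module gives
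$$\mathbb P(n\geq m^3)\leq e^{-C_3m^2}\prod_{\alpha>0}\bigl(1-e^{-(\xi,\alpha)/2m}\bigr)^{-{\rm mult}\,\alpha}\leq e^{Cm-C_3m^2}.$$
Here we used that each unit interval contains a bounded number of the values $(\xi,\alpha)$, counted with multiplicity. So, with probability tending to $1$, the path $B^m-\hat B^m$ has Lipschitz constant at most $Cm^3$ on $[0,T]$. Its increment over an interval of length $u$ is then at most
$$\min(4m^{-1/3},Cm^3u)\leq(4m^{-1/3})^{9/10}(Cm^3u)^{1/10}=C'u^{1/10}.$$
The lemma follows. \fin

\end{document}
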